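# Boundary Layers and the Uncentered Central Limit Theorem for the Ginzburg-Landau ∇φ Interface Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar Ginzburg-Landau model on $nD\cap\mathbf Z^2$ with boundary values $nF(x/n)+f(x/n)$, where $F$ is smooth and $f$ is continuous. We prove that the height minus its limit shape, with no further centering, converges to an inhomogeneous Gaussian free field. The limit has boundary condition $f+\Theta$, where $\Theta$ is a continuous function of the local slope and normal, determined by a half-plane problem. We need a mild condition on the rational normals of $\partial D$, which cannot be dropped. We also show that $\Theta$ need not vanish for affine $F$. This extends Miller's central limit theorem to curved profiles and corrects its boundary condition at non-zero tilt.

## 1. Introduction

Let $D\subset\mathbf R^2$ be a bounded domain with smooth boundary, and put $D_n=nD\cap\mathbf Z^2$. The Ginzburg-Landau (GL) model is the random function $h^n$ on $D_n$ with density proportional to $\exp(-\sum_bV(\nabla h(b)))$, the sum running over the bonds that meet $D_n$. Outside $D_n$ we prescribe the heights
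$$\psi_n(x)=nF(x/n)+f(x/n),\qquad F\in C^\infty(\mathbf R^2),\quad f\in C(\mathbf R^2).$$
We keep the hypotheses of Miller [Mi] on the interaction:

1. $V$ is even;
2. $0<c_-\le V''\le c_+<\infty$;
3. $V''$ is $\ell$-Lipschitz.

To leading order the surface is deterministic. The function $n^{-1}h^n(n\,\cdot)$ concentrates at the minimizer $\bar u$ of $\int_D\sigma(\partial u)$ with boundary values $F$, where $\sigma$ is the surface tension [FS, DGI, FSa].

Central limit theorems in infinite volume are due to Naddaf and Spencer [NS] and to Giacomin, Olla and Spohn [GOS]. Miller [Mi] treated bounded planar domains with affine $F$. Armstrong and Wu [AW] proved that $\sigma\in C^{2,\beta}$ and identified the covariance through its Hessian. Recent work enlarges the class of interactions at zero tilt [BCS, O]. For lozenge tilings, Laslier [La] obtained Gaussian fluctuations around curved limit shapes.

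In the plane, macroscopic averages of $h^n$ have fluctuations of order one. Describing $h^n-n\bar u(\cdot/n)$ therefore requires knowing the mean height up to $o(1)$. For comparison, the quantitative hydrodynamic limit of Armstrong and Dario [AD] has an error of order $\sqrt{n\log n}$ in these units. We show that at order one the bulk contributes nothing to the mean, while a microscopic layer along the boundary does contribute.

### 1.1. Main Results

Let $\nu(z)$ be the inner unit normal at $z\in\partial D$, and set
$$\lambda(z)=\nu(z)\cdot\partial(F-\bar u)(z),\qquad A=\partial^2\sigma,\qquad \mathcal L=-\operatorname{div}\big(A(\partial\bar u)\,\partial\,\cdot\,\big).$$
The *$\mathcal L$-GFF with boundary condition* $g\in C(\partial D)$ is the Gaussian field whose mean is the $\mathcal L$-harmonic extension of $g$ and whose covariance is the Dirichlet Green's function of $\mathcal L$. Writing $[y]$ for the lattice point nearest to $y$, define
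$$X^n(z)=\big(h^n([nz])-n\bar u([nz]/n)\big)\mathbf 1_{\{[nz]\in D_n\}}.$$

Call $(D,F)$ *regular* if almost every $z\in\partial D$ satisfies at least one of the following:

- (i) $\nu(z)$ is not a multiple of an integer vector;
- (ii) $\lambda(z)=0$ and $\partial D$ is straight near $z$;
- (iii) $\partial F(z)=\partial\bar u(z)=0$.

This holds for all $F$ if the curvature of $\partial D$ vanishes only on a null set, for instance if $\partial D$ is analytic. It also holds for affine $F$ on convex domains, and for $F=0$ on every smooth domain.

**Theorem 1.1 (Central Limit Theorem).** *There is a continuous function $\Theta:\mathbf R^2\times\mathbf R\times S^1\to\mathbf R$, depending only on $V$, with the following property. If $(D,F)$ is regular, then for every $s>0$ the field $X^n$ converges in law, in the norm topology of $H^{-s}(\mathbf R^2)$, to the $\mathcal L$-GFF on $D$ with boundary condition*
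$$z\longmapsto f(z)+\Theta\big(\partial\bar u(z),\lambda(z),\nu(z)\big).$$
*There are non-regular pairs $(D,F)$ for which $X^n$ does not converge.*

The function $\Theta$ comes from a half-plane problem. Fix $(p,\lambda,\nu)$ and $t>0$. Consider the GL model on $\{y\in\mathbf Z^2\cap[-R,R]^2:y\cdot\nu>-t\}$. Give it the boundary values $p\cdot y+\lambda(y\cdot\nu+t)$ where $y\cdot\nu\le -t$, and $p\cdot y$ elsewhere. Let $\Phi^R(t)$ be the mean height at the origin.

**Theorem 1.2.** *(a) The limit $\Phi(t)=\lim_{R\to\infty}\Phi^R(t)$ exists. There is $\delta>0$ such that, for every $\vartheta\in C_c^\infty(0,\infty)$,*
$$\int\Phi(rt)\vartheta(t)\,dt=\Theta(p,\lambda,\nu)\int\vartheta+O(r^{-\delta})\qquad(r\to\infty),$$
*uniformly in $p$, $\nu$ and bounded $\lambda$. Moreover $\Theta(0,0,\nu)=0$.*

*(b) For $V(x)=\frac12x^2-\ell\cos x$ there is an absolute constant $c_*>0$ such that*
$$\Theta(p,0,e_1)=-c_*\,\ell\sin p_1+o(\ell)\qquad(\ell\downarrow0).$$

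For $F=0$, Theorem 1.1 recovers Miller's theorem in a stronger topology. For $F(z)=p\cdot z$ with $p\ne0$, Theorem 1.1 of [Mi] asserts that the limit has boundary condition $f$. Its proof uses that affine boundary values produce an affine mean; see the proof of Lemma 7.2 in the arXiv version. This is true at $p=0$ by symmetry, but Theorem 1.2(b) shows that it fails in general. Indeed, for that potential with $\ell$ small and $\sin p_1\ne0$, the correction is non-zero on an arc of every smooth boundary. No result of [Mi] is used below.

We do not treat higher dimensions or degenerate potentials, and we give no rate in Theorem 1.1.

### 1.2. Outline

Section 2 recalls the dynamic coupling of [FS, Mi]. Section 3 bounds the linearized correctors, treating the dynamics as a homogenization problem as in [AD]. It combines sensitivity estimates in the manner of Gloria and Otto [GO], Nash's entropy [Na], and a stationarity argument of Delmotte and Deuschel [DD].

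Section 4 contains the key estimate: at scale $N$, the mean flux is determined by the mean slope up to $O(N^{-1-\delta})$. The curvature term of order $N^{-1}$ cancels by symmetry. A related cancellation is known for symmetric elliptic equations [BFFO].

Section 5 proves Theorem 1.2. The function $\Theta$ is an analogue of the boundary layer tail of periodic homogenization [GM, AKMP, FK], where rational normals are also exceptional. Section 6 proves Theorem 1.1, and an appendix collects the random walk estimates.

## 2. The Ginzburg-Landau Model

### 2.1. Notation

Bonds $b=(x,x+e_i)$ are positively oriented and have midpoint $x_b$. We write $\nabla v(b)=v(x+e_i)-v(x)$ and define $\nabla\cdot$ by $\sum_xv\,\nabla\cdot G=-\sum_bG\,\nabla v$. The average of $v$ over the endpoints of $b$ is $\tilde v(b)$, so that $\nabla(vv')=\tilde v\nabla v'+\tilde v'\nabla v$.

Continuum derivatives are written $\partial$ and $\operatorname{div}$. A vector, or a vector field evaluated at $x_b$, is identified with its component along $b$. Lattice functions are extended to be constant on the unit cells centered at sites. We put $Q_r(x)=\mathbf Z^2\cap(x+[-r,r]^2)$ and $Q_r=Q_r(0)$.

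The $\ell^2$ norm is $\|\cdot\|$, and the $L^q$ norm in probability is $\|\cdot\|_q$. The exponent $\varepsilon>0$ is arbitrarily small and $\delta>0$ is some fixed exponent; both may change from line to line. We write $X\prec a$ if $\|X\|_q\lesssim N^\varepsilon a$ for all $q$ and $\varepsilon$. Constants depend on $V$ only through $c_\pm$ and an upper bound for $\ell$. Explicit factors of $\ell$ matter only in §5.3.

### 2.2. Langevin Dynamics

Let $\Lambda$ be finite, with boundary values $\psi$ and an external field $\kappa$. The GL model then has density proportional to $\exp(-\sum V(\nabla h)+\sum\kappa h)$. Its mean flux $j=\mathbf EV'(\nabla h)$ satisfies
$$\nabla\cdot j+\kappa=0\quad\text{on }\Lambda.\tag{2.1}$$
It is the invariant law of
$$dh=(\nabla\cdot V'(\nabla h)+\kappa)\,dt+\sqrt2\,dW,$$
where the $W(x)$ are independent two-sided Brownian motions.

The difference of two solutions solves $\partial_tz=\nabla\cdot(\mathsf c\nabla z)+\kappa-\kappa'$, with $c_-\le\mathsf c\le c_+$. The dynamics thus contracts exponentially and has a unique stationary solution, which is a function of the past of $W$. We always use such solutions, driven by the same $W$.

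The random walk with rates $\mathsf c$, run backward in time, exits $\Lambda$ with an exponential tail on the time scale $\operatorname{diam}(\Lambda)^2$. Hence
$$|h-h'|(x)\le E_x^{\rm walk}|\psi-\psi'|(\text{exit point})+C\operatorname{diam}(\Lambda)^2\max|\kappa-\kappa'|.\tag{2.2}$$

### 2.3. Brascamp-Lieb Inequalities

Let $G_\Lambda$ be the Green's function of the discrete Laplacian on $\Lambda$. Uniformly in $\psi$ and $\kappa$, the variable $\sum v(h-\mathbf Eh)$ is sub-Gaussian with variance proxy $C\sum v(x)G_\Lambda(x,y)v(y)$. See [BL] and [DGI, Section 2].

## 3. Correctors

In Sections 3 and 4 we may assume that $V$ is smooth, with $|V'''|\le\ell$. The conclusions used afterwards concern finite-volume Gibbs expectations, and they pass to the limit under mollification.

Work on the torus $(\mathbf Z/N\mathbf Z)^2$, regarding its functions as periodic on $\mathbf Z^2$. Let $\overline W=N^{-2}\sum_xW(x)$. For $p\in\mathbf R^2$, let $\phi^p$ be the stationary solution with zero spatial sum of
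$$d\phi^p=\nabla\cdot J^p\,dt+\sqrt2\,d(W-\overline W),\qquad J^p=V'(p+\nabla\phi^p).$$
It is reversible, with marginal density proportional to $\exp(-\sum V(p+\nabla\phi))$. Let $e^{-N^2\sigma_N(p)}$ be the normalizing constant, and put $A_N=\partial^2\sigma_N$.

Set $a=V''(p+\nabla\phi^p)$. The derivative $\chi=\chi^p_\xi=\xi\cdot\partial_p\phi^p$ is the stationary zero-sum solution of
$$\partial_t\chi=\nabla\cdot Y,\qquad Y=Y^p_\xi=a(\xi+\nabla\chi)=\xi\cdot\partial_pJ^p.$$
By translation invariance, $\mathbf E\phi^p=\mathbf E\chi=0$, $\mathbf EJ^p=\partial\sigma_N(p)$ and $\mathbf EY=A_N(p)\xi$. Stationarity gives $\mathbf E\sum Y\nabla\chi=0$. Therefore $\xi\cdot A_N\xi=N^{-2}\mathbf E\sum a(\xi+\nabla\chi)^2$, and $c_-\le A_N\le c_+$.

The adjoint corrector $\chi^*$ is the stationary zero-sum solution of
$$-\partial_t\chi^*=\nabla\cdot Y^*,\qquad Y^*=a(\xi+\nabla\chi^*).$$
By reversibility, $(\chi^*,Y^*)$ run backward has the law of $(\chi,Y)$.

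We shall use the following **reflection symmetry**. Replace $W(x)$ by $-W(-x)$. Then each $v\in\{\phi^p,\chi,\chi^*\}$ becomes $x\mapsto-v(-x)$, while $a$ and $Y^*$ are evaluated on the reflected bond.

**Lemma 3.1.** *Uniformly in $p,p'\in\mathbf R^2$ and $|\xi|\le1$:*

*(a) $\phi^p(t,x)\prec1$ and $\chi(t,x)\prec\ell$.*

*(b) $\operatorname{Var}Y(t,b)\lesssim\ell^2N^\varepsilon$, and $\operatorname{Var}\int k(t)Y(t,b)\,dt\lesssim\ell^2N^\varepsilon\int k^2$ for deterministic $k$.*

*(c) $\|\nabla\chi^p_\xi(t,b)-\nabla\chi^{p'}_\xi(t,b)\|_2+|A_N(p)-A_N(p')|\lesssim N^\varepsilon|p-p'|$.*

*Proof.* Let $K(t)=1+\max_b|\nabla\chi(t,b)|$. The energy inequality and the spectral gap of the torus give $K\lesssim N^2$ deterministically. Since $|\partial_t\chi|\lesssim K$, we have $K(t+s)\le e^{C|s|}K(t)$. Consequently $\overline K=\sup_{|t|\le N^3}K(t)$ satisfies $\|\overline K\|_q\lesssim N^{3/q}\|K(0)\|_q$.

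We use the Gaussian Poincaré inequality $\|X-\mathbf EX\|_q\lesssim\|\,|\mathfrak DX|\,\|_q$ for $q\ge2$ [Pi]. Here $\mathfrak D$ is the Malliavin derivative. Thus $|\mathfrak DX|$ is the largest derivative of $X$ along perturbations $dW\mapsto dW+v\,dt$ with $\int\|v\|^2dt\le1$. Exponential contraction justifies differentiating the stationary solutions.

*Step 1: sensitivity.* We may take $v$ with zero spatial sum. The variations $z$ of $\phi^p$ and $z'$ of $\chi$ solve
$$\partial_tz=\nabla\cdot(a\nabla z)+\sqrt2v,\qquad\partial_tz'=\nabla\cdot(a\nabla z'+g),\qquad|g|\lesssim\ell K|\nabla z|.\tag{3.1}$$
For $t\le0$, let $\pi_t$ solve $-\partial_t\pi=\nabla\cdot(a\nabla\pi)$ with $\pi_0=\delta_{x_0}$. Lemma A.1 and the spectral gap give
$$\|\pi_t-N^{-2}\|^2\lesssim(1+|t|)^{-1}e^{-c|t|/N^2}.$$
By Duhamel's formula, $\sup|z|^2\lesssim\log N$. This proves $\phi^p\prec1$.

Put $T=N^{2+\varepsilon}$. Test the identity
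$$\partial_tz^2=\nabla\cdot(a\nabla z^2)-\sum_{b\ni x}a|\nabla z|^2+2\sqrt2\,zv$$
against $\pi$. This gives
$$\int_{-T}^0\sum_b\tilde\pi|\nabla z|^2\lesssim\sup|z|^2+\sup|z|\Big(\int_{-T}^0\|\pi_t\|^2\Big)^{1/2}\lesssim N^\varepsilon.$$
The entropy of $\pi_t$ is at most $2\log N$, so
$$\int_{-\infty}^0\sum_b|\nabla\pi|^2/\tilde\pi\le\int_{-\infty}^0\sum_b\nabla\pi\,\nabla\log\pi\lesssim\log N.$$
Now $z'(0,x_0)=-\int\sum g\,\nabla\pi$, and the times before $-T$ contribute $O(\ell)$ by the spectral gap. Cauchy-Schwarz and the last two displays yield
$$|\mathfrak D\chi(0,x_0)|\lesssim\ell N^\varepsilon\overline K.\tag{3.2}$$
It follows that $\|\max_x|\chi(0,x)|\|_q\lesssim\ell N^{\varepsilon+5/q}\|K(0)\|_q$.

*Step 2: closing the estimate.* The function $\xi\cdot x+\chi$ solves the homogeneous equation on $\mathbf Z^2$. Propagate its two summands from time $-r^2$ to time $0$. By Lemma A.1,
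$$K(0)\lesssim r+r^{-\alpha_0}\max_x|\chi(-r^2,x)|.$$
Take $L^q$ norms and choose $r^{\alpha_0}$ to be a large multiple of $N^{\varepsilon+5/q}$. The last term is then absorbed by the left side. As $\varepsilon$ is arbitrary and $q$ can be taken large, $\overline K\prec1$. This proves (a). The first bound in (b) follows, since $|a-V''(p)|\le\ell|\nabla\phi^p|$.

*Step 3: time averages.* Let $Z=\mathfrak D_{0,0}\phi^p$ and $Z'=\mathfrak D_{0,0}\chi$ be the derivatives with respect to the noise at time $0$ and site $0$. For $t>0$ they solve (3.1) with $v=0$, starting from $\sqrt2(\delta_0-N^{-2})$ and $0$. The energy identity with weight $1+t$ gives
$$\int_0^\infty(1+t)\|\nabla Z\|^2\lesssim1+\int_0^\infty\|Z\|^2\lesssim\log N,$$
$$\int_0^\infty(1+t)\|\nabla Z'\|^2\lesssim\int_0^\infty\|Z'\|^2+\ell^2\int_0^\infty(1+t)K^2\|\nabla Z\|^2.$$
By space-time stationarity and (3.2),
$$\mathbf E\int_0^\infty\|Z'\|^2=\mathbf E|\mathfrak D\chi(0,0)|^2\lesssim\ell^2N^\varepsilon.$$
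Both $Z$ and $Z'/\ell$ are deterministically $O(N^Ce^{-ct/N^2})$, so times beyond $N^3$ are negligible. Since $|\mathfrak D_{0,0}Y|\lesssim\ell K|\nabla Z|+|\nabla Z'|$, we obtain
$$I:=\int_0^\infty(1+t)^{1+\varepsilon}\,\mathbf E\|\mathfrak D_{0,0}Y(t)\|^2dt\lesssim\ell^2N^{C\varepsilon}.$$
Use the Poincaré inequality, Cauchy-Schwarz in $t$, and stationarity once more:
$$\operatorname{Var}\int kY(t,b)\,dt\lesssim\mathbf E\sum_y\iint_{s<t}k(t)^2(1+t-s)^{1+\varepsilon}|\mathfrak D_{s,y}Y(t,b)|^2\le I\int k^2.$$

*Step 4: dependence on $p$.* By (a), $a^p-a^{p'}\prec|p-p'|$. The difference $y=\chi^p-\chi^{p'}$ solves
$$\partial_ty=\nabla\cdot\big(a^p\nabla y+(a^p-a^{p'})(\xi+\nabla\chi^{p'})\big).$$
The stationary energy identity and translation invariance give the bound on $\nabla y$. The bound on $A_N$ follows from $A_N\xi=\mathbf EY$. ∎

## 4. The Mean Flux

Fix $\alpha\in(0,\frac12]$ and a profile $U$ on $\mathbf R^2$ with
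$$|\partial^2U|\lesssim N^{-1},\qquad[\partial^2U]_\alpha\lesssim N^{-1-\alpha}.$$
Write $P=\partial U$, $P_b=P(x_b)$ and $S_N(b)=\partial\sigma_N(P_b)$.

Let $h$ be the GL model with data $(\psi,\kappa)$ on a set $\Lambda$ of $\ell^\infty$-diameter less than $N$. We embed $\Lambda$ in the torus and use the same noise. Put $m=\mathbf Eh$ and $\mu=m-U$. Let $M\ge1$ be an upper bound for the three quantities
$$\max_{\partial\Lambda}|\psi-U|,\qquad N^2\max|\kappa|,\qquad\sup\Big\{\sum v\,\nabla\cdot S_N:\ v=0\text{ off }\Lambda,\ \|\nabla v\|\le1\Big\}.\tag{4.1}$$

### 4.1. The Two-Scale Expansion

Define $\hat h(t,x)=U(x)+\phi^{P(x)}(t,x)$ and $w=h-\hat h$.

**Proposition 4.1.** *We have $\mathbf E\max_\Lambda|h-U|^2\lesssim M^2N^\varepsilon$. If $\Lambda=Q_{N/3}$, then also*
$$\sum_{b\subset Q_{N/4}}\big(\mathbf E|\nabla w|^2+|\nabla\mu|^2+|j-S_N|^2\big)\lesssim M^2N^\varepsilon.\tag{4.2}$$

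*Proof.* Let $\hat J(b)=J^{P_b}(b)$, so that $\mathbf E\hat J=S_N$. Then
$$V'(\nabla h)-\hat J=\mathsf c\nabla w+\rho,\qquad\rho=V'(\nabla\hat h)-\hat J,$$
with $c_-\le\mathsf c\le c_+$. For $x\in b$ we have $|P(x)-P_b|\lesssim N^{-1}$, so $\rho\prec N^{-1}$ by Lemma 3.1(a). On $\Lambda$,
$$dw=\big(\nabla\cdot(\mathsf c\nabla w+\rho)+\Xi+\nabla\cdot S_N+\kappa\big)dt+\sqrt2\,d\overline W,$$
where $\Xi(x)=\nabla\cdot\hat J(x)-\nabla\cdot J^{P(x)}(x)-\nabla\cdot S_N(x)$.

The variable $\Xi(x)$ is a signed sum of the four centered differences $J^{P_b}(b)-J^{P(x)}(b)$. Each of these is an average of fluxes $Y^p_\xi(b)$ with $|\xi|\lesssim N^{-1}$. By Lemma 3.1(b), the spectral measure of the stationary process $\Xi(\cdot,x)$ has total mass and density $O(N^{\varepsilon-2})$. Their sum $\mathfrak m$ over $x\in\Lambda$ thus has mass and density $O(N^\varepsilon)$.

Let $T$ be the stationary solution, vanishing off $\Lambda$, of
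$$dT=(\Delta T+\Xi)\,dt+\sqrt2\,d\overline W.$$
By Itô's formula, the part forced by $\overline W$ has expected Dirichlet energy $|\Lambda|N^{-2}\le1$. The spectrum of $-\Delta$ on $\Lambda$ lies in $[cN^{-2},8]$. The spectral representation of $\Xi$ therefore bounds the expected energy of the other part by
$$\int\sup_{cN^{-2}\le e\le8}\frac{e}{\omega^2+e^2}\,\mathfrak m(d\omega)\lesssim\int\frac{\mathfrak m(d\omega)}{|\omega|+N^{-2}}\lesssim N^\varepsilon.$$

Write $w=T+w_0+w_1$, where $w_0$ is the stationary solution, vanishing off $\Lambda$, of
$$\partial_tw_0=\nabla\cdot\big(\mathsf c\nabla w_0+\rho+(\mathsf c-1)\nabla T\big)+\nabla\cdot S_N+\kappa.$$
The stationary energy identity and (4.1) give $\mathbf E\|\nabla w_0\|^2\lesssim M^2N^\varepsilon$. The planar inequality $\max|v|^2\lesssim\log N\,\|\nabla v\|^2$ then bounds $T$ and $w_0$ uniformly.

Finally, $\partial_tw_1=\nabla\cdot(\mathsf c\nabla w_1)$, with boundary values $\psi-U-\phi^{P(x)}(t,x)$. By Lemma 3.1(a) and the equation for $\phi^p$, the supremum of $|\phi^{P(x)}(t,x)|$ over $x\in\partial\Lambda$ and a time interval of length $N^3$ is $\prec1$. The walk survives $k$ such intervals with probability at most $Ce^{-ck}$. Hence $\max|w_1|\prec M$, which completes the proof of the first claim.

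For the second claim, test the equation for $w_1$ with $\zeta^2w_1$, where $\zeta$ is a cutoff at scale $N$. Stationarity gives
$$\mathbf E\|\nabla(\zeta w_1)\|^2\lesssim\|\nabla\zeta\|^2\,\mathbf E\max|w_1|^2\lesssim M^2N^\varepsilon.$$
This bounds $\nabla w$ in (4.2). It remains to note that $\nabla\mu=\mathbf E\nabla w$ and $j-S_N=\mathbf E(\mathsf c\nabla w+\rho)$. ∎

### 4.2. Cancellation of the Curvature Term

Let $L=\lceil N^{\alpha/2}\rceil$, so that
$$(L/N)^{1+\alpha}\lesssim N^{-1-\alpha/4},\qquad(L/N)^2\lesssim N^{-3/2}.\tag{4.3}$$
Fix an even probability function $\theta$ supported in $Q_L$, with $\theta\lesssim L^{-2}$ and $|\nabla\theta|\lesssim L^{-3}$. For a site $x$, with $p=P(x)$, define
$$\mathcal D_\xi(x)=\sum_b\tilde\theta(b-x)\Big[\xi\,(j-\partial\sigma_N(p))-(A_N(p)\xi)(\nabla m-p)\Big](b).$$

**Proposition 4.2.** *If $\Lambda=Q_{N/3}$ and $|\xi|\le1$, then*
$$N^{-2}\sum_{x\in Q_{N/6}}|\mathcal D_\xi(x)|\lesssim\ell M^2N^{-1-\delta}.$$

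*Proof.* Translate $x$ to the origin, and use the correctors at slope $p=P(0)$. Write $\operatorname{av}$ for averages over $Q_{L+2}$, and set
$$\mathcal E^2=\operatorname{av}\mathbf E|\nabla w|^2+M^2N^{-2}.$$
Let $u=h-U(0)-p\cdot x-\phi^p$. Then
$$\Gamma:=V'(\nabla h)-J^p=a\nabla u+E,\qquad|E|\lesssim\min(|\nabla u|,\ell|\nabla u|^2).$$
For a function $v$, put $v^\circ=v-\sum\theta v$.

*Step 1: an exact identity.* Let $\eta=(\chi^*_\xi)^\circ$. The noise in the equation for $u$ is constant in space, so $u^\circ$ is differentiable in time. The stationary process $\sum\theta\eta u^\circ$ has derivative
$$\sum\theta\eta(\nabla\cdot\Gamma+\kappa)-\sum\theta u^\circ\,\nabla\cdot Y^*,$$
which must have mean zero. The term with $\kappa$ has mean zero because $\mathbf E\eta=0$. Sum by parts, using
$$Y^*\nabla u=(\xi+\nabla\chi^*)(\Gamma-E),\qquad\sum(A_N\xi)\nabla(\theta u^\circ)=0.$$
Since $\mathbf E\Gamma=j-\partial\sigma_N(p)$ and $\mathbf E\nabla u=\nabla m-p$, the result is
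$$\mathcal D_\xi=\mathbf E\sum\big[\tilde\theta(\xi+\nabla\chi^*)+\tilde\eta\nabla\theta\big]E+\mathcal B(u),\tag{4.4}$$
where
$$\mathcal B(v)=\mathbf E\sum\nabla\theta\,\big[\tilde\eta\,a\nabla v-\widetilde{v^\circ}\,(Y^*-A_N\xi)\big].$$

*Step 2: the curvature term.* Define
$$\Pi(x)=\tfrac12x\cdot\partial^2U(0)x,\qquad\hat\Pi(x)=\Pi(x)+\chi^p_{\partial\Pi(x)}(x).$$
Under the reflection symmetry, $\hat\Pi$ becomes $\hat\Pi(-\,\cdot)$ and $\eta$ becomes $-\eta(-\,\cdot)$. The bracket in $\mathcal B(\hat\Pi)$ is therefore even in law, whereas $\nabla\theta$ is odd. Hence
$$\mathcal B(\hat\Pi)=0.\tag{4.5}$$

*Step 3: the remainder.* Let $y=u-\hat\Pi$. We claim that
$$\operatorname{av}\mathbf E\big(|\nabla y|^2+|\partial_ty^\circ|^2\big)\lesssim N^\varepsilon\mathcal E^2,\tag{4.6}$$
the time derivative being taken on $Q_{L+1}$. We have
$$y-w=\big[U-U(0)-p\cdot x-\Pi\big]+\big[\phi^{P(x)}-\phi^p-\chi^p_{\partial\Pi(x)}\big](x).$$
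The first bracket has gradient $O((L/N)^{1+\alpha})$. In the gradient of the second across $b$, we may evaluate $P$ and $\partial\Pi$ at $x_b$, at a cost $\prec N^{-1}$. What remains is
$$\nabla\big(\phi^{P_b}-\phi^p-\chi^p_{P_b-p}\big)(b)+\nabla\chi^p_{P_b-p-\partial\Pi(x_b)}(b).$$
By Lemma 3.1(a,c), its $L^2$ norm is at most $CN^\varepsilon((L/N)^2+(L/N)^{1+\alpha})$. With (4.3), this proves the bound on $\nabla y$.

Next, $\nabla\hat\Pi\prec L/N$. For $b\ni x$ we have
$$a\nabla\hat\Pi(b)-Y^p_{\partial\Pi(x)}(b)\prec N^{-1},$$
while $\partial_t\hat\Pi(x)=\nabla\cdot Y^p_{\partial\Pi(x)}(x)$. Therefore $\nabla\cdot(a\nabla\hat\Pi)-\partial_t\hat\Pi\prec N^{-1}$. Up to a spatial constant,
$$\partial_ty=\nabla\cdot(a\nabla y+E)+\kappa+\big(\nabla\cdot(a\nabla\hat\Pi)-\partial_t\hat\Pi\big).$$
Since $|E|\lesssim|\nabla y|+|\nabla\hat\Pi|^2$ and the discrete divergence is a bounded operator, (4.6) follows.

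*Step 4: conclusion.* By Lemma 3.1(a) and (4.6), the first term of $\mathcal B(y)$ is $O(\ell N^\varepsilon L^{-1}\mathcal E)$.

For the second term, use stationarity to average over $t\in[0,\tau]$, and split $y^\circ(t)=y^\circ(0)+(y^\circ(t)-y^\circ(0))$. The Poincaré inequality on $Q_{L+2}$ gives $\operatorname{av}\mathbf E|y^\circ|^2\lesssim N^\varepsilon L^2\mathcal E^2$. Lemma 3.1(b), applied to $Y^*$, and (4.6) then bound this term by
$$C\ell N^\varepsilon(\tau^{-1/2}+\tau/L)\,\mathcal E.$$
Choose $\tau=L^{2/3}$.

It remains to bound the first term of (4.4). The variables $\chi^*$ are at most $N^\varepsilon$ outside an event of probability $O(N^{-100})$. That event is negligible, since $\nabla u\prec M$ by Proposition 4.1 and §2.3. So this term is at most
$$C\ell N^\varepsilon\big(\operatorname{av}\mathbf E|\nabla u|^2+M^2N^{-2}\big)\lesssim\ell N^\varepsilon(\mathcal E^2+L^2N^{-2}).$$
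Altogether,
$$|\mathcal D_\xi(x)|\lesssim\ell N^\varepsilon\big(L^{-1/3}\mathcal E+\mathcal E^2+L^2N^{-2}\big).$$
By (4.2), the average of $\mathcal E^2$ over $x$ is $O(M^2N^{\varepsilon-2})$. The proposition follows for any $\delta<\alpha/6$. ∎

**Corollary 4.3.** *Let $\Lambda=Q_{N/3}$. Let $G$ be a vector field supported in $[-N/8,N/8]^2$, with $|G|\le1$ and $[G]_\gamma\le N^{-\gamma}$ for some $\gamma\in(0,\frac12]$. Then there is $\delta>0$, depending also on $\gamma$, such that*
$$\Big|\sum_b\big[G\,(j-S_N)-(A_N(P)G)\nabla\mu\big](b)\Big|\lesssim M^2N^{1-\delta}.$$

*Proof.* In $\mathcal D_\xi(x)$, replace $\partial\sigma_N(p)$ by $S_N$ and $\nabla m-p$ by $\nabla\mu$. The terms linear in $x_b-x$ cancel because $\theta$ is even. By Lemma 3.1(c) and (4.3), the error is $O(N^{\varepsilon-1-\alpha/4})$.

Now take $\xi=G(x)$ and sum over $x$. Moving the arguments of $G$ and $A_N(P)G$ from $x$ to $x_b$ costs at most $CN^\varepsilon(L/N)^\gamma\cdot MN^{1+\varepsilon}$, by (4.2). ∎

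### 4.3. The Surface Tension

The surface tension of [FS] is $\sigma=\lim_N(\sigma_N-\sigma_N(0))$. We need the following rates; compare [AW, AD].

**Lemma 4.4.** *Uniformly in $p$,*
$$|\partial\sigma_N-\partial\sigma|\lesssim\ell N^{-1-\delta},\qquad|A_N-A|\lesssim N^{-1/2}.$$
*Moreover $A\in C^{1/2}$ and $c_-\le A\le c_+$.*

*Proof.* Let $N\le N'\le2N$. Take the field $p\cdot x+\phi^p$ on the torus of side $N'$, subtract its height at a site outside $Q_{N/3}$, and add back the value of $p\cdot x$ there. Condition on its values outside that box.

Apply Proposition 4.2 with $U=p\cdot x$. Here $\mathbf EM^2\lesssim N^\varepsilon$ by Lemma 3.1(a). After averaging over the conditioning, $j=\partial\sigma_{N'}(p)$ and $\nabla m=p$. Hence $|\partial\sigma_{N'}-\partial\sigma_N|\lesssim\ell N^{-1-\delta}$.

Interpolating with Lemma 3.1(c) gives $|A_{N'}-A_N|\lesssim N^{-1/2}$. Sum both bounds dyadically. Finally,
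$$|A(p)-A(p')|\lesssim N^{-1/2}+N^\varepsilon|p-p'|,$$
and we choose $N\asymp|p-p'|^{-1}$. ∎

Standard elliptic theory [GT, Chapters 6, 11, 13, 14] now gives $\bar u\in C^{2,\alpha}(\overline D)$ for some $\alpha\in(0,\frac12]$, with $\operatorname{div}\partial\sigma(\partial\bar u)=0$. We extend $\bar u$ to a compactly supported $C^{2,\alpha}$ function on $\mathbf R^2$.

## 5. Boundary Layers

### 5.1. Localization

We treat two settings together.

- **(I)** $\Omega=D_n$, $U=n\bar u(\cdot/n)$, $\psi=\psi_n$ and $|\kappa|\lesssim n^{-2}$. Only scales $N\lesssim n$ occur.
- **(II)** $\Omega=\{y\in\mathbf Z^2:y\cdot\nu>-t\}$, $U=p\cdot y$, $\psi=U+\lambda(y\cdot\nu+t)$ and $\kappa=0$.

Let $d(x)$ be the distance from $x$ to the boundary of the corresponding continuum domain. For a rectangle $Q$, let $h_Q$ be the model on $\Omega\cap Q$ with boundary values $\psi$ on $\Omega^c$ and $U$ on $\Omega\setminus Q$.

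We first check that $M\lesssim1$ in (4.1) for these models. Only the third quantity, in setting (I), needs comment. Let $S(b)$ be the flux of $\partial\sigma(P)$ through the unit segment dual to $b$. Lemma 4.4 and the midpoint rule give
$$|S_N-S|\lesssim N^{-1-\delta}.\tag{5.1}$$
Also $\nabla\cdot S(x)=0$ whenever the cell of $x$ lies in $nD$. A box of side $N$ contains $O(N)$ other sites of $\Omega$, and at these $\nabla\cdot S=O(n^{-1-\alpha})$. The bound on $M$ follows from $\max|v|^2\lesssim\log N\,\|\nabla v\|^2$.

**Lemma 5.1.** *Let $x\in\Omega$, $R\ge r\ge1+d(x)$ and $Q\supset Q_R(x)$. There is a coupling for which*
$$\Big\|\max_{\Omega\cap Q_r(x)}|h_Q-h_{Q_R(x)}|\Big\|_2\lesssim R^\varepsilon(r/R)^{\alpha_0}.$$
*Moreover $\big\|\max_{\Omega\cap Q_r(x)}|h_Q-U|\big\|_2\lesssim r^\varepsilon$.*

*Proof.* Put $Q^k=Q\cap Q_{2^kR}(x)$. Condition $h_{Q^{k+1}}$ on its values outside $Q^k$, and couple it with $h_{Q^k}$. The boundary values differ only outside $Q_{2^kR}(x)$. By Proposition 4.1, their maximal difference is $O((2^kR)^\varepsilon)$ in $L^2$.

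By (2.2) and Lemma A.2, the difference on $Q_r(x)$ is smaller by a factor $C(r/2^kR)^{\alpha_0}$. Glue these couplings and sum over $k$. For the last claim, take $R=r$ and apply Proposition 4.1 to $h_{Q_r(x)}$. ∎

In particular, $\mu=\mathbf Eh_Q-U$ and $j$ converge as $Q\uparrow\mathbf Z^2$. We keep the same letters for the limits, which satisfy
$$|\mu(x)|\lesssim(1+d(x))^\varepsilon.\tag{5.2}$$
Below, $\partial\mu$ is the distributional gradient of the piecewise constant function $\mu$.

**Lemma 5.2.** *Let $x\in\Omega$, with $r=d(x)$ sufficiently large. Let $g$ be supported in $B(x,r/10)$, with $|\partial g|\le r^{-1}$ and $[\partial g]_\gamma\le r^{-1-\gamma}$. Then*
$$\Big|\int A(P)\partial g\cdot\partial\mu-\sum g\kappa\Big|\lesssim r^{-\delta},\qquad\int_{B(x,r/10)}|\partial\mu|\lesssim r^{1+\varepsilon}.$$

*Proof.* Take $N=\lfloor r\rfloor$, and condition $h_Q$ on its values outside $Q_{N/3}(x)$. By Lemma 5.1, the resulting $M$ satisfies $\mathbf EM^2\lesssim r^\varepsilon$. Average (4.2) and Corollary 4.3 over the conditioning, with $G=r\,\partial g$, and let $Q\uparrow\mathbf Z^2$. The second claim follows from (4.2).

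For the first claim, make two replacements. Replace $\partial g$ by $\nabla g$ in the factor multiplying $j-S_N$. Replace $A_N(P)\partial g$ by the flux of $A(P)\partial g$ through the dual segment. Each costs $O(r^{-\delta})$, by (4.2) and Lemma 4.4. Finally, $\sum j\nabla g=\sum g\kappa$ by (2.1), and $\sum S_N\nabla g=O(r^{-\delta})$ by (5.1). ∎

### 5.2. Proof of Theorem 1.2(a)

The limit $\Phi$ exists by Lemma 5.1, and $|\Phi(t)|\lesssim(1+t)^\varepsilon$. By translation covariance, in setting (II) we have $\mu(y)=\Phi(t+y\cdot\nu)$ at every site $y\in\Omega$.

Shift coordinates so that the half-plane is $\{y\cdot\nu>0\}$ and the lattice is $y_0+\mathbf Z^2$. Take $\beta\in C_c^\infty(0,\infty)$ and $\beta_0\in C_c^\infty(\mathbf R)$ with $\int\beta_0=1$. Put
$$g(y)=\beta(y\cdot\nu/r)\,\beta_0(y\cdot\nu^\perp/r).$$
Lemma 5.2 and a finite partition of unity give $\int\mu\operatorname{div}(A\partial g)=O(r^{-\delta})$, where $A=A(p)$.

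Replace this integral by a lattice sum, at cost $O(r^{\varepsilon-1})$, and average $y_0$ over a unit cell. The tangential derivatives integrate to zero, leaving
$$\int\Phi(rt)\beta''(t)\,dt=O(r^{-\delta}).\tag{5.3}$$
Every test function $\vartheta$ with $\int\vartheta=\int t\vartheta=0$ has the form $\beta''$.

Choose $\vartheta_1$ and $\vartheta_2$ with moments $(\int\vartheta,\int t\vartheta)$ equal to $(1,0)$ and $(0,1)$. Put $I_i(r)=\int\Phi(rt)\vartheta_i(t)\,dt$. Then (5.3) gives
$$I_1(r')=I_1(r)+O(r^{-\delta})\quad(r\le r'\le2r),\qquad I_2(2r)=2I_2(r)+O(r^{-\delta}).$$
So $I_1(r)=\Theta+O(r^{-\delta})$ for some $\Theta$. Since $I_2(r)=O(r^\varepsilon)$, the second relation forces $I_2(r)=O(r^{-\delta})$. Decomposing a general $\vartheta$ proves the expansion.

The integral $\int\Phi^R(rt)\vartheta_1(t)\,dt$ is continuous in $(p,\lambda,\nu)$ by dominated convergence. The limits $R\to\infty$ and then $r\to\infty$ are locally uniform, so $\Theta$ is continuous. If $p=0$ and $\lambda=0$, then $\Phi=0$ because $V$ is even. ∎

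### 5.3. Proof of Theorem 1.2(b)

Take $\Omega=\{x_1\ge1\}$, $\lambda=0$ and $V'(x)=x+\ell\sin x$, with $0<\ell\le\frac12$. All constants below are uniform in $\ell$.

The mean $\mu$ depends only on $k=x_1$. Put $\Delta_k=\mu(k+1)-\mu(k)$, with $\mu(0)=0$. The flux $j$ is divergence-free and invariant under vertical shifts, so it is constant on horizontal bonds. By (4.2), that constant is $\partial_1\sigma(p)$. Consequently
$$\Delta_k=\ell(s_\infty-s_k),\tag{5.4}$$
where $s_k$ is the mean of $\sin\nabla h$ across a bond from column $k$ to column $k+1$, and $s_\infty=(\partial_1\sigma(p)-p_1)/\ell$. In particular $|\Delta_k|\le2\ell$.

Apply Proposition 4.2 with $\xi=e_1$ in the box $Q_{N/3}(Ne_1)$, conditioning as in Lemma 5.2. Together with Lemma 4.4, it gives
$$\sum_{|k-N|\le N/6}|\Delta^\theta_k|\lesssim\ell N^{-\delta}.$$
Here $\Delta^\theta_k$ is the $\tilde\theta$-average of the increments, whose bond midpoints are weighted symmetrically about $k$.

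For fixed $G\in C_c^\infty(0,\infty)$, cover the support of $G(\cdot/r)$ by boundedly many such windows. Removing the symmetric averaging costs $O(\ell L^2/r)$. Hence
$$\Big|\sum_kG\big((k+\tfrac12)/r\big)\Delta_k\Big|\lesssim\ell r^{-\delta}.$$
Let $\zeta$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Summation by parts and part (a) show that $\sum_k\zeta((k+\frac12)/r)\Delta_k\to\Theta(p,0,e_1)$. Summing the last display dyadically, with $G=\zeta(\cdot/2)-\zeta$, we get
$$\Big|\ell^{-1}\Theta(p,0,e_1)-\sum_{k\ge0}\zeta\big((k+\tfrac12)/r\big)(s_\infty-s_k)\Big|\lesssim r^{-\delta}.\tag{5.5}$$

Now let $\ell\downarrow0$. By Lemmas 5.1 and 4.4, $s_k$ and $s_\infty$ are approximated by finite-volume quantities uniformly in $\ell$. They therefore converge to their Gaussian values:
$$s_k\to e^{-v_k/2}\sin p_1,\qquad s_\infty\to e^{-1/4}\sin p_1.$$
Here $v_k$ is the effective resistance across the $k$-th bond in the wired half-plane, and $\frac12$ is the resistance across a bond of $\mathbf Z^2$. Rayleigh monotonicity gives $v_k\le\frac12$, and the reflection principle gives $v_0=1-2/\pi<\frac12$.

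Letting $r\to\infty$ in (5.5) proves the claim with
$$c_*=\sum_{k\ge0}\big(e^{-v_k/2}-e^{-1/4}\big)>0.$$
The series converges because its terms are non-negative and (5.5) bounds its partial sums. ∎

## 6. The Central Limit Theorem

Work in setting (I). Take $\kappa(x)$ to be the integral of a fixed $\kappa_0\in C_c^\infty(\mathbf R^2)$ over the cell of $x$ scaled by $1/n$.

Fix a smooth $\zeta$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\omega(t)=(t\zeta(t))'$. Then $\omega'$ is supported in $[1,2]$ and has integral one. For $z\in\partial D$, define
$$B_{n,r}(z)=\int r^{-1}\omega'(t/r)\,\mu(nz+t\nu(z))\,dt.$$

**Lemma 6.1.** *Let $\eta\in L^q(D)$, $q>2$, have norm at most one. Let $g$ solve $\mathcal Lg=\eta$ with zero boundary values. For large fixed $r$, as $n\to\infty$,*
$$\int_D\mu(nz)\eta(z)\,dz=\int_{\partial D}B_{n,r}\;\nu\cdot A(\partial\bar u)\partial g+\int_Dg\kappa_0+O(r^{-\delta})+o(1),$$
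*uniformly in $\eta$.*

*Proof.* Write $\eta$ as the divergence of a Hölder continuous field. Then [GT, Theorem 8.34] gives $\|g\|_{C^{1,\gamma}(\overline D)}\lesssim1$ for some $\gamma>0$.

Put $g_n=g(\cdot/n)$, and decompose $\zeta(d/r)g_n$ using a Whitney partition of unity of $nD$. At each dyadic distance $s\gtrsim r$ from the boundary there are $O(n/s)$ pieces. Since $g=0$ on $\partial D$, each piece is $O(s/n)$ times a function admissible in Lemma 5.2. Summing $s^{-\delta}$ over the scales gives
$$\int A(P)\,\partial\big(\zeta(d/r)g_n\big)\cdot\partial\mu=\int_Dg\kappa_0+O(r^{-\delta})+o(1).$$

Next,
$$\partial\big(\zeta(d/r)g_n\big)-\omega(d/r)\partial g_n=r^{-1}\zeta'(d/r)\,(g_n\partial d-d\,\partial g_n).$$
This field is supported in $\{r\le d\le2r\}$, where it is $O(n^{-1}(r/n)^\gamma)$. By Lemma 5.2, the mass of $|\partial\mu|$ in that layer is $O(nr^\varepsilon)$. We may therefore use the test field $\omega(d/r)A(P)\partial g_n$ instead, at cost $o(1)$.

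Integrating by parts gives
$$\int\mu\,\omega(d/r)\,n^{-2}\eta(\cdot/n)-\int\mu\,r^{-1}\omega'(d/r)\,\partial d\cdot A(P)\partial g_n.$$
By (5.2), the first integral is $\int_D\mu(nz)\eta(z)\,dz+o(1)$. In the coordinates $nz+t\nu(z)$, the second is the boundary integral in the statement, up to $o(1)$. ∎

**Lemma 6.2.** *If $(D,F)$ is regular and $\varphi\in C(\partial D)$, then*
$$\limsup_{n\to\infty}\Big|\int_{\partial D}\big(B_{n,r}-f-\Theta(\partial\bar u,\lambda,\nu)\big)\varphi\Big|\lesssim r^{-\delta}\int_{\partial D}|\varphi|.$$

*Proof.* Fix $R\ge4r$. For $z\in\partial D$ and $t\in[r,2r]$, put
$$x=[nz+t\nu(z)],\qquad t_n=(x-nz)\cdot\nu(z).$$
Write $\Phi_z$ and $\Phi^R_z$ for the half-plane functions with parameters $(\partial\bar u(z),\lambda(z),\nu(z))$.

On $Q_{R+1}(x)$, the profile $U$ is affine with slope $\partial\bar u(z)$ up to $o(1)$. Also
$$\psi_n(y)-U(y)=f(z)+\lambda(z)(y-nz)\cdot\nu(z)+o(1)$$
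there. Suppose that $D_n$ and the tangent half-plane at $nz$ contain the same sites of this box. Then Lemma 5.1, (2.2) and Lemma A.2 give
$$\mu(x)=f(z)+\Phi^R_z(t_n)+O(R^\varepsilon(r/R)^{\alpha_0})+o(1).\tag{6.1}$$
The same error allows $\Phi_z$ in place of $\Phi_z^R$. We let $n\to\infty$ and then $R\to\infty$, treating three parts of the boundary.

*(i) Irrational normals.* On this set, the function $z\mapsto k\cdot z$ has non-zero tangential derivative for every $k\in\mathbf Z^2\setminus\{0\}$. By the Riemann-Lebesgue lemma, $y=x-nz-t\nu$ is asymptotically uniform on the unit cell and independent of $(z,t)$.

The hypothesis of (6.1) fails only if a site of the box is within $CR^2/n$ of the tangent line. This happens on a set of vanishing measure. The function $\Phi_z^R(t+y\cdot\nu)$ is bounded and almost everywhere continuous in $(z,t,y)$. Hence $B_{n,r}$ converges weakly to
$$f+\iint r^{-1}\omega'(t/r)\,\Phi_z(t+y\cdot\nu)\,dy\,dt=f+\int\omega'(t)\Phi_z(rt)\,dt+O(r^{\varepsilon-1}).$$
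By Theorem 1.2(a), this equals $f+\Theta+O(r^{-\delta})$.

*(ii) Straight pieces with $\lambda=0$ and a rational normal.* Write $\nu=k/|k|$ with $k\in\mathbf Z^2$ primitive. Here (6.1) applies for all large $n$. With the parameters frozen, its right side is periodic in $nz$ with period $|k|$.

The lattice lines parallel to the boundary lie at distances $t_i$ from it, spaced by $1/|k|$, and each has one site per period. The period average of $B_{n,r}-f$ is therefore, up to the errors in (6.1),
$$|k|^{-1}\sum_i\Phi_z(t_i)\,r^{-1}\omega'(t_i/r)+O(r^{\varepsilon-1}).$$
Because $\lambda=0$, the function $\Phi_z$ is constant on each interval $(i/|k|,(i+1)/|k|]$. The sum thus equals $\int\omega'(t)\Phi_z(rt)\,dt+O(r^{\varepsilon-1})$, uniformly in $k$ and in the offset. We conclude as in (i).

*(iii) Points with $\partial F=\partial\bar u=0$.* Whatever the shape of $D_n$ in the box, zero boundary values give mean zero. So (6.1) holds with $\Phi_z^R=0$, and $\Theta=0$. ∎

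**Proof of Theorem 1.1.** Let $m_0$ be the $\mathcal L$-harmonic extension of $f+\Theta(\partial\bar u,\lambda,\nu)$. Combine Lemmas 6.1 and 6.2, let $r\to\infty$, and use Green's identity. This gives
$$\int_D\mu(nz)\eta(z)\,dz\longrightarrow\int_Dm_0\eta+\int_D\kappa_0\,\mathcal L^{-1}\eta.\tag{6.2}$$
The part of the support of $X^n$ outside $D$ is negligible by (5.2).

Fix $\eta\in C_c^\infty(\mathbf R^2)$. Tilting the law of $h^n$ by $e^{s\langle X^n,\eta\rangle}$ amounts to taking $\kappa_0=s\eta$. The derivative in $s$ of $\log\mathbf Ee^{s\langle X^n,\eta\rangle}$ is the mean of $\langle X^n,\eta\rangle$ under this tilted law. By (6.2) and bounded convergence,
$$\log\mathbf Ee^{s\langle X^n,\eta\rangle}\longrightarrow s\int_Dm_0\eta+\frac{s^2}2\int_D\eta\,\mathcal L^{-1}\eta\qquad(s\in\mathbf R).$$
This identifies the finite-dimensional limits.

We turn to tightness. Lemma 6.1 at a fixed $r$, together with (5.2), shows that $\mathbf EX^n$ is bounded in $L^{q'}$ for every $q'<2$. It is therefore bounded in every $H^{-s}$ with $s>0$.

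For $0<s<1$, let $k_s(z)\lesssim|z|^{2s-2}$ be the Bessel kernel defining the $H^{-s}$ norm. By §2.3 and the logarithmic bound on $G_{D_n}$,
$$\mathbf E\|X^n-\mathbf EX^n\|_{H^{-s}}^2\lesssim\iint_{B\times B}\big(1+|\log|z-z'||\big)\,k_s(z-z')\,dz\,dz'<\infty,$$
where $B$ is a fixed ball containing all the supports. Rellich's theorem now gives tightness in every $H^{-s}$.

Finally, we show that regularity cannot be dropped. Take $V(x)=x^2/2$ and $f=0$. Let $\partial D$ contain a segment of the line $\{z_1=c\}$, with $c$ irrational and inner normal $e_1$, and suppose that almost all its other normals are irrational. Choose $F$ vanishing on $\partial D$ with $\lambda=1$, so that $\bar u=0$.

For $\nu=e_1$ we have $\Phi(t)=t-\lceil t\rceil$. By (6.1), $B_{n,r}=-\{nc\}+o(1)$ on the segment, where $\{\cdot\}$ is the fractional part. On the rest of the boundary, case (i) applies.

Choose a non-zero $\eta\ge0$ in $C_c^\infty(D)$. Its Green potential has positive inner normal derivative, so Lemma 6.1 shows that $\mathbf E\langle X^n,\eta\rangle$ does not converge. The variances are bounded, and hence $X^n$ does not converge in law. ∎

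## Appendix A. Symmetric Random Walks

Consider the walk on $\mathbf Z^2$ with symmetric time-dependent rates in $[c_-,c_+]$. Let $\pi(x,y)$ be its transition kernel over a time interval of length $t$. The following estimates are taken from [GOS, Propositions B.3, B.4, B.6]; see also [DD, Section 4].

**Lemma A.1 (Nash-Aronson and Nash continuity estimates).** *There are $C,c,\alpha_0>0$, depending only on $c_\pm$, such that*
$$\pi(x,y)\le\frac C{1\vee t}\exp\Big(-\frac{c|x-y|}{1\vee\sqrt t}\Big),\qquad\pi(x,y)\ge\frac c{1\vee t}\quad\text{if }|x-y|\le\sqrt t.$$
*Moreover $|\nabla(\pi v)|\le Ct^{-\alpha_0/2}\sup|v|$ for bounded $v$.*

We decrease $\alpha_0$ if necessary so that it also serves in the next lemma.

**Lemma A.2.** *Suppose that $|Q_s(x_0)\setminus\Omega|\ge c_0s^2$ for all $s\ge1$. The walk started in $Q_r(x_0)$ leaves $Q_R(x_0)$ before leaving $\Omega$ with probability at most $C(r/R)^{\alpha_0}$. The constants depend only on $c_\pm$ and $c_0$.*

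*Proof.* By the lower bound in Lemma A.1, a walk started in $Q_s(x_0)$ lies outside $\Omega$ at time $8s^2$ with probability at least some $c_1>0$. By the upper bound and the strong Markov property, it leaves $Q_{Ks}(x_0)$ before that time with probability at most $c_1/2$, provided $K$ is large. Iterate over the scales $s=(K+1)^ir$. ∎

The hypothesis holds at every boundary site in settings (I) and (II), with a constant independent of $n$ and $\nu$.
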